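\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{rmk}[thm]{Remark}
}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\eps}{{\epsilon}}
\newcommand{\Leb}{\operatorname{Leb}}
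\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\essinf}{\operatorname{ess\,inf}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Positive Entropy Implies Broadband Power Spectra for Smooth Maps and Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that chaotic signals from smooth dynamical systems always have a broadband power spectrum $S(\omega)$. For every $C^2$ diffeomorphism or flow on a compact manifold, every invariant probability measure, and every H\"older observable whose time series has positive entropy, $\log S$ is locally integrable. Nothing is assumed about mixing or decay of correlations, and zero Lyapunov exponents are allowed. In this generality, $S$ need not be bounded away from zero for any H\"older observable.

For real analytic flows and observables, we show moreover that chaos limits the decay of $S(\omega)$ at high frequency. For any ergodic measure, the exponential decay rate is at most $\pi d_u/h$, where $h$ is the entropy of the time series and $d_u$ is the unstable dimension. For SRB measures, $S(\omega)$ is bounded below in logarithmic average by $e^{-\pi|\omega|/\lambda}$, where $\lambda$ is the largest Lyapunov exponent seen by the observable. Both bounds are attained.
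\end{abstract}

\section{Introduction}

Consider an invertible measure preserving system $f_t:X\to X$ on a probability space $(X,\mu)$, where $t$ runs over $\Z$ (a map) or over $\R$ (a flow), and write $f=f_1$. A real observable $v\in L^2(X)$ has power spectrum
\[
S(\omega)=\lim_{n\to\infty}\frac1n\int_X\Bigl|\sum_{t=0}^{n-1}e^{it\omega}v\circ f_t\Bigr|^2\,d\mu,\qquad \omega\in\R,
\]
with the sum replaced by $\int_0^n\cdots dt$ for flows. Let $\sigma$ be the spectral measure of $v$. This is the finite symmetric measure on $\R/2\pi\Z$ or on $\R$ such that $\int_X v\circ f_t\,v\,d\mu=\int e^{it\omega}\,d\sigma(\omega)$. The expression under the limit is a Fej\'er mean of $\sigma$. Hence $S$ exists almost everywhere, and $S/2\pi$ is the density of the absolutely continuous part of $\sigma$.

Since the experiments of Gollub and Swinney~\cite{GS75}, a spectrum that is spread over all frequencies has been a standard indicator of chaos. Melbourne and Gottwald~\cite{MG08,GM16} justified this for systems modelled by Young towers, under hypotheses on the rate of mixing. For most systems to which the indicator is applied, no such model or rate is available. The basic question is whether chaos alone forces a broadband spectrum, and for which observables. We answer it here, with chaos understood as positive entropy.

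Let $h(v)$ denote the {\em entropy of the time series}, that is, the Kolmogorov-Sinai entropy of $f$ on the $\sigma$-algebra generated by all the functions $v\circ f_t$. Thus $h(v)=0$ precisely when $v$ is measurable with respect to the Pinsker $\sigma$-algebra $\Pi$, the largest factor with zero entropy.

\begin{thm}\label{thm-broad}
Let $f_t$ be a $C^2$ diffeomorphism or flow on a compact manifold $X$, and let $\mu$ be any invariant Borel probability measure. If $v:X\to\R$ is H\"older and $h(v)>0$, then
\[
\int_J|\log S(\omega)|\,d\omega<\infty\quad\text{for every bounded interval $J$.}
\]
In particular, $S(\omega)>0$ for almost every $\omega$.

When $\mu$ has positive entropy, the hypothesis $h(v)>0$ holds typically.\footnote{As in~\cite{GM16}, a property holds {\em typically} if the exceptions lie in a closed subspace of infinite codimension in the space of H\"older functions with a fixed exponent.} When $(f,\mu)$ has the $K$-property, it holds unless $v$ is constant almost everywhere.
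\end{thm}

\begin{rmk}
(i) For maps, Szeg\H{o}'s theorem identifies $\exp\{\frac1{2\pi}\int_0^{2\pi}\log S\,d\omega\}$ with the mean square error of the best linear one-step forecast from the infinite past. So this error is positive for every observable in Theorem~\ref{thm-broad}. In contrast, it vanishes for generic measure preserving maps and generic $L^2$ observables~\cite{KK24}. Also, positivity of $S$ almost everywhere is a hypothesis under which~\cite[Section~3]{GM09} shows that the $0$--$1$ test for chaos returns the value $1$. Theorem~\ref{thm-broad} verifies this hypothesis.

\vspace{1ex}\noindent(ii) There is little room to improve the conclusion. For maps, it says that $S(\omega)=|\sum_{k\ge0}a_ke^{ik\omega}|^2$ for a nonzero real sequence $a\in\ell^2$. Conversely, every nonzero real $a\in\ell^1$ occurs (Proposition~\ref{prop-shape}). The uniform lower bounds of~\cite{MG08,GM16} fail in our setting, and they can fail for all H\"older observables at once (Proposition~\ref{prop-Grill}).

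\vspace{1ex}\noindent(iii) Continuity of $v$ is not enough. Take a $K$-automorphism and $v$ as in the theorem. The continuous observable $\sum_{k\in\Z}b_k\,v\circ f^k$, $b\in\ell^1$, has spectrum $|\sum_k b_ke^{ik\omega}|^2S(\omega)$, and this can vanish on an interval without vanishing identically.
\end{rmk}

\subsection{Earlier results on broadband spectra}

Ruelle~\cite{Ruelle86} described the analytic structure of $S$ for Axiom~A systems. In~\cite{MG08}, $S$ is shown to be typically bounded away from zero for uniformly hyperbolic maps and for Young towers with exponential tails. The paper~\cite{GM16}, which is our starting point, obtains the same conclusion for nonuniformly expanding maps whose return time lies in $L^p$ for some $p>2$. It also shows that $S$ is typically nonvanishing for intermittent maps with nonsummable correlations, provided that the H\"older exponent is large enough. These results give pointwise information that is not available in general.

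At the level of abstract ergodic theory, Rokhlin and Sinai~\cite{RS61} proved that the Koopman operator has countable Lebesgue spectrum on the orthogonal complement of $L^2(\Pi)$. For a given observable with $h(v)>0$, this yields only that $S>0$ on some set of positive measure. Combined with a theorem of Fr\k{a}czek~\cite{Fraczek97}, it yields the existence of smooth observables with $S>0$ almost everywhere. Closer in spirit to Theorem~\ref{thm-broad} is the theory of finitely valued processes, which cannot have a spectral gap unless they are periodic; see Borichev, Sodin and Weiss~\cite{BSW18}. For such processes, positive entropy means that the past does not determine the present, so $\log S\in L^1$ is immediate from Szeg\H{o}'s theorem. That argument does not apply to smooth observables, since by delay embedding their past generically does determine the present.

Our proof makes no attempt to estimate the autocorrelation function. It uses a single auxiliary function $w$, supplied by the work of Ledrappier and Young~\cite{LY1}, whose correlation with $v$ decays in one direction of time.

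\subsection{High frequencies for analytic flows}

For flows, there is a second well-known feature of chaotic spectra: they decay exponentially as $\omega\to\infty$. Frisch and Morf~\cite{FM81} related such decay to singularities in complex time, and Sigeti~\cite{Sigeti95} proposed on numerical grounds that the rate is governed by the positive Lyapunov exponents. An exponential upper bound is an easy consequence of analyticity. The problem is to show that the decay is no faster.

We make the following assumption.
\begin{itemize}
\item[(A)] $X$ is a compact real analytic manifold, $f_t$ is the flow of a smooth vector field, $\mu$ is ergodic, and $v:X\to\R$ is smooth. The vector field and $v$ are real analytic on a neighbourhood of the support of $\mu$.\footnote{This covers compactly supported ergodic measures for analytic differential equations on $\R^d$: cut off the vector field far from the support and regard it as a vector field on a large torus.}
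\end{itemize}
Define the {\em decay rate}
\[
\kappa(v)=\sup\Bigl\{\kappa\ge0:\int_\R e^{\kappa|\omega|}S(\omega)\,d\omega<\infty\Bigr\}.
\]
Let $\lambda_1>\lambda_2>\cdots$ be the Lyapunov exponents, with Oseledets spaces $E_i(x)$. Let $d_u$ and $d_s$ be the numbers of positive and negative exponents, counted with multiplicity. Define $\lambda(v)$ to be the largest $\lambda_i$ such that $dv|_{E_i(x)}\neq0$ on a set of positive measure. So $\lambda(v)=\lambda_1$ unless $dv$ annihilates $E_1$ almost everywhere. We call $\mu$ an {\em SRB measure} if $\lambda_1>0$ and the conditional measures on unstable manifolds are absolutely continuous. Any number of zero exponents is permitted, and ergodic absolutely continuous measures with $\lambda_1>0$ are included.

\begin{thm}\label{thm-high}
Assume {\rm (A)}.

(a) We have $\kappa(v)>0$. If $h(v)>0$, then
\[
\kappa(v)\le\frac{\pi\min\{d_u,d_s\}}{h(v)}.
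\]

(b) If $\mu$ is an SRB measure and $\lambda(v)>0$, then $\log S$ is locally integrable and
\begin{align}\label{eq-high}
\liminf_{R\to\infty}\frac1{\log R}\int_1^R\frac{\log S(\omega)}{\omega}\,\frac{d\omega}{\omega}\ge-\frac{\pi}{\lambda(v)}.
\end{align}
In particular, $\kappa(v)\le\pi/\lambda(v)$.
\end{thm}

\begin{rmk}
(i) The last assertion follows from~\eqref{eq-high}, because the inequality $\log S\le-\kappa\omega+e^{\kappa\omega}S$ gives
\begin{align}\label{eq-upper}
\limsup_{R\to\infty}\frac1{\log R}\int_1^R\frac{\log S(\omega)}{\omega}\,\frac{d\omega}{\omega}\le-\kappa(v).
\end{align}
Estimate~\eqref{eq-high} says more. For instance, the set of frequencies where $S(\omega)<e^{-\kappa\omega}$ has upper logarithmic density at most $\pi/(\kappa\lambda(v))$.

\vspace{1ex}\noindent(ii) Equality holds in both parts for geodesic flows on closed hyperbolic surfaces (Proposition~\ref{prop-geo}), so the constant $\pi$ is optimal. Analyticity of $v$ is needed, since the $C^\infty$ observable $\int e^{-t^2}v\circ f_t\,dt$ has infinite decay rate.

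\vspace{1ex}\noindent(iii) For the first coordinate on the classical Lorenz attractor, we obtain that $S>0$ almost everywhere and $0<\kappa(v)\le\pi/\lambda_1$ (Corollary~\ref{cor-Lorenz}).
\end{rmk}

We know of two earlier results in this direction. Cheskidov, Jolly and Van Vleck~\cite{CJV08} bound a quantity related to the rate of volume distortion in terms of the radius of analyticity in time. Parker, Cao, Avdoshkin, Scaffidi and Altman~\cite{PCASA19}, in connection with the quantum bound on chaos~\cite{MSS16}, consider classical spin systems at infinite temperature whose Lanczos coefficients grow linearly. Their inequality $\lambda_L\le4\alpha$ corresponds to $\kappa\le\pi/\lambda$ in our notation. The constant, and the idea of comparing decay of the spectrum with growth of polynomial degree, are therefore already present in~\cite{PCASA19}. Theorem~\ref{thm-high} applies to arbitrary analytic flows and to singular measures, such as those on strange attractors, and it bounds the density $S$ itself from below.

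\vspace{1ex}
Section~\ref{sec-crit} states an abstract criterion, Theorem~\ref{thm-main}, and deduces Theorem~\ref{thm-broad} from it, together with a version for intermittent maps. The criterion is proved in Section~\ref{sec-proof}, and Theorem~\ref{thm-high} is proved in Section~\ref{sec-high}. Section~\ref{sec-ex} contains the examples. We write $A\ll B$ for $A=O(B)$, and $|\cdot|_p$ for the $L^p$ norm.

\section{One-sided decay of correlations}
\label{sec-crit}

In the next two statements, $f_t$ is any invertible measure preserving map or measurable flow on a standard probability space $(X,\mu)$.

\begin{thm}\label{thm-main}
Let $v,w\in L^2(X)$ be real, let $S$ be the power spectrum of $v$, and suppose that
\[
G(t)=\int_X v\circ f_{-t}\;w\,d\mu
\]
is not identically zero.

(a) If $G(t)=O(e^{-ct})$ as $t\to+\infty$ for some $c>0$, then $\log S$ is locally integrable.

(b) If $f_t$ is a flow and $G(t)=O(\exp(-ce^{at}))$ as $t\to+\infty$ for some $a,c>0$, then in addition
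\[
\liminf_{R\to\infty}\frac1{\log R}\int_1^R\frac{\log S(\omega)}{\omega^2}\,d\omega\ge-\frac\pi a.
\]
\end{thm}

Nothing is required as $t\to-\infty$. For this reason, the hypothesis can be checked using contraction in place of mixing.

\begin{cor}\label{cor-pairs}
Let $v$ be bounded and measurable. Suppose that there is a nonzero finite measure $\nu$ on $X\times X$, with both marginals absolutely continuous with respect to $\mu$, such that for $\nu$-almost every $(x,y)$,
\[
v(x)\neq v(y)\quad\text{and}\quad\limsup_{t\to+\infty}t^{-1}\log|v(f_{-t}x)-v(f_{-t}y)|<0.
\]
Then $\log S$ is locally integrable.
\end{cor}

\begin{proof}
Exchanging the coordinates if necessary, we can suppose that $v(x)>v(y)$ on a set of positive measure. Let $p_1,p_2$ be the densities of the marginals. Let $E$ consist of the pairs such that $v(x)>v(y)$, $p_1(x)\le K$, $p_2(y)\le K$, and
\[
|v(f_{-t}x)-v(f_{-t}y)|\le Ke^{-t/K}\quad\text{for all rational times $t\ge0$.}
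\]
Then $\nu(E)>0$ for $K$ large. The marginals of $\nu|_E$ have densities $w_1,w_2\le K$. Taking $w=w_1-w_2$, we obtain
\[
G(t)=\int_E\{v(f_{-t}x)-v(f_{-t}y)\}\,d\nu(x,y).
\]
Hence $G(0)>0$. Since $G$ is continuous, $|G(t)|\le\nu(E)Ke^{-t/K}$ for all $t\ge0$. Theorem~\ref{thm-main}(a) applies.
\end{proof}

\subsection{Application to smooth systems}
\label{sec-smooth}

Let $f$ be a $C^2$ diffeomorphism of a compact manifold, and let $\mu$ be ergodic with entropy $h_\mu(f)>0$. For almost every $x$, the set
\[
W^u(x)=\Bigl\{y:\limsup_{n\to\infty}n^{-1}\log d(f^{-n}x,f^{-n}y)<0\Bigr\}
\]
is an immersed manifold of dimension $d_u$. Given a measurable partition $\xi$, we write $\xi(x)$ for the atom containing $x$ and $\mu^\xi_x$ for the conditional measure on it. By Ledrappier and Young~\cite[Theorem~B, Lemma~3.1.1, Corollary~5.3]{LY1}, there is a measurable partition $\xi$ such that:
\begin{itemize}
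\item[(U1)] $f^{-1}\xi$ refines $\xi$. For almost every $x$, the atom $\xi(x)$ lies in $W^u(x)$ and contains a neighbourhood of $x$ in $W^u(x)$.
\item[(U2)] $H(f^{-1}\xi\,|\,\xi)=h_\mu(f)<\infty$.
\item[(U3)] Modulo null sets, a function is $\Pi$-measurable if and only if it is $f^n\xi$-measurable for all $n\ge0$.
\end{itemize}
These properties persist when $\xi$ is replaced by $f^{-k}\xi$.

If $\mu$ is ergodic for a flow, then it is ergodic for $f_\tau$ for all but countably many~$\tau$. Our statements are unaffected by a linear rescaling of time. So for ergodic flows we always suppose that $f=f_1$ is ergodic. Note that $\Pi$ is invariant under each $f_t$, since $f_t$ commutes with $f$.

\begin{pfof}{Theorem~\ref{thm-broad}}
Suppose first that $\mu$ is ergodic. Since $h(v)>0$, the function $v$ is not $\Pi$-measurable. By (U3), it is not measurable with respect to $\zeta=f^n\xi$ for some $n$. The measure $\int_X\mu^\zeta_x\times\mu^\zeta_x\,d\mu(x)$ has both marginals equal to $\mu$, and it gives positive mass to $\{(x,y):v(x)\ne v(y)\}$. Let $\nu$ be its restriction to this set. By (U1), $\nu$-almost every pair lies in one unstable manifold, so $d(f_{-t}x,f_{-t}y)\to0$ exponentially fast. As $v$ is H\"older, Corollary~\ref{cor-pairs} applies.

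In general, let $\mu=\int\mu_e\,dP(e)$ be the ergodic decomposition. Let $h_e(v)$ and $S_e(\omega)$ be the entropy and power spectrum for $\mu_e$. We define $S_e(\omega)$ using $\liminf$, so that it is jointly measurable. Then $h(v)=\int h_e(v)\,dP$, and $S\ge\int S_e\,dP$ by Fatou's lemma. Fix $J$. By the ergodic case, there is a set $A$ with $P(A)>0$ and a constant $C$ such that $\int_J|\log S_e|\,d\omega\le C$ for $e\in A$. By Jensen's inequality,
\[
\log S\ge\log P(A)+P(A)^{-1}\int_A\log S_e\,dP,
\]
and the right-hand side is integrable over $J$. Also $\log S\le S\in L^1(J)$.

Finally, the H\"older functions with $h(v)=0$ are those in $L^2(\Pi)$, and they form a closed subspace. If $h_\mu(f)>0$, then $L^2(\Pi)$ has infinite codimension in $L^2(X)$ by~\cite{RS61}. H\"older functions are dense in $L^2(X)$, so the subspace has infinite codimension too. The $K$-property means that $\Pi$ is trivial.
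\end{pfof}

\subsection{Application to intermittent maps}

The criterion also covers the noninvertible maps in~\cite[Section~2]{GM16}. We recall the properties that we need. The map $f$ acts on a bounded metric space $X$. There is a subset $Y$ with an at most countable partition $\alpha$ and an integrable return time $r$, constant on each $a\in\alpha$, with $\gcd\{r(a)\}=1$. The map $F=f^r$ sends each $a$ bijectively onto $Y$, with uniform expansion and bounded distortion. Moreover, $d(f^\ell y,f^\ell y')\le Cd(Fy,Fy')$ for $y,y'\in a$ and $0\le\ell<r(a)$. The measure $\mu$ is obtained in the usual way from the absolutely continuous $F$-invariant probability measure $\mu_Y$.

\begin{prop}\label{prop-NUE}
For such maps, $\log S\in L^1(0,2\pi)$ for every H\"older observable that is not constant almost everywhere.
\end{prop}

This includes the Pomeau-Manneville maps in~\cite{GM16} for all $\gamma\in(0,1)$, with no restriction on the H\"older exponent.

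\begin{proof}
The natural extension of $F$ acts on $\alpha^\N\times Y$, where $(b,y)$ records a point $y$ and a sequence $b$ of inverse branches. By bounded distortion, its invariant measure is equivalent to the product $\mu^-\times\mu_Y$ of its marginals. Let $\hat f$ be the discrete suspension over this system with height $r$. This is an invertible extension of $(f,\mu)$, and the lift of $v$ has the same power spectrum as $v$.

The backward orbits of $(b,y)$ and $(b,y')$ follow the same branches. For almost every $b$, the number of returns grows linearly in time by the ergodic theorem. Hence the projections of these orbits to $X$ approach each other exponentially fast. Fix $k\ge0$, restrict $\mu^-\times\mu_Y\times\mu_Y$ to $\{v(f^ky)\neq v(f^ky')\}$, and let $\nu$ be the image of this measure under $(b,y,y')\mapsto(\hat f^k(b,y),\hat f^k(b,y'))$. If $\nu\ne0$ for some $k$, then Corollary~\ref{cor-pairs} applies.

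Otherwise, for each $k\ge0$ there is a constant $c_k$ with $v\circ f^k=c_k$ almost everywhere on $Y$. Evaluating on $a$ gives $c_{k+r(a)}=c_k$ for all $k$ and $a$. Since $\gcd\{r(a)\}=1$, the sequence $c_k$ is constant, and so $v$ is constant almost everywhere.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}
\label{sec-proof}

The tools in this section are classical. They go back to F.~and M.~Riesz, Szeg\H{o} and Carleman; see~\cite{Duren,Koosis}.

\subsection{Local integrability}

Project $w$ onto the cyclic subspace generated by $v$. By the spectral theorem, there exists $g\in L^2(\sigma)$ such that $G(t)=\int e^{its}g(s)\,d\sigma(s)$. For maps, we extend $g$ and $\sigma$ periodically to $\R$ in what follows, and integrals over $t$ are to be read as sums.

Since $G$ is bounded and is $O(e^{-ct})$ as $t\to+\infty$, the functions
\[
\hat G(z)=\int G(t)e^{-izt}\,dt,\qquad \hat G_+(z)=\int_{t>0}G(t)e^{-izt}\,dt,
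\]
are holomorphic on $\{0<\Im z<c\}$ and $\{\Im z<c\}$ respectively. On the line $\Im z=y$, the function $\hat G$ is the Fourier transform of $G(t)e^{yt}$, so $\hat G\not\equiv0$. For $z=\omega+iy$,
\begin{align}\label{eq-Poisson}\nonumber
\hat G(z)&=\int G(t)e^{-i\omega t-y|t|}\,dt+\hat G_+(z)-\hat G_+(\bar z)\\
&=\int_\R\frac{2y}{(s-\omega)^2+y^2}\,g(s)\,d\sigma(s)+\hat G_+(z)-\hat G_+(\bar z).
\end{align}
The first term is $2\pi$ times the Poisson integral of $g\,d\sigma$. By Fatou's theorem, $\hat G$ has nontangential boundary values $g(\omega)S(\omega)$ for almost every $\omega\in\R$.

Let $\Omega=\{|z-\omega_0|<R,\ \Im z>0\}$, where $\omega_0\in\R$ and $R<c$. By~\eqref{eq-Poisson}, $|\hat G|$ has a harmonic majorant on $\Omega$. Hence its composition with a Riemann map is a nonzero element of the Hardy space $H^1$. By~\cite[Chapter~2]{Duren}, $\log|\hat G|$ is integrable on $\partial\Omega$ with respect to the harmonic measure $m_{z_0}$ of any $z_0\in\Omega$, and
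\begin{align}\label{eq-Jensen}
\log|\hat G(z_0)|\le\int_{\partial\Omega}\log|\hat G|\,dm_{z_0}.
\end{align}

\begin{pfof}{Theorem~\ref{thm-main}(a)}
Harmonic measure has a positive continuous density on the open diameter of $\Omega$. Since $\omega_0$ is arbitrary, $\log|gS|$ is locally integrable on $\R$. Now $2\log|gS|=\log S+\log(|g|^2S)$, so
\begin{align}\label{eq-log}
2\log|gS|-|g|^2S\le\log S\le S.
\end{align}
Both $S$ and $|g|^2S$ are locally integrable, and the result follows.
\end{pfof}

\subsection{The logarithmic average}

\begin{pfof}{Theorem~\ref{thm-main}(b)}
Now $\hat G$ is holomorphic on the upper half plane, so we can take $\omega_0=0$ and $R$ arbitrarily large. For $y=\Im z\ge0$,
\[
|\hat G_+(z)|\ll\int_0^\infty e^{yt-ce^{at}}\,dt\le\sup_{t\in\R}e^{(y+1)t-ce^{at}}
\le\exp\Bigl(\frac{y+1}{a}\log\frac{y+1}{ac}\Bigr).
\]
The other two terms in~\eqref{eq-Poisson} are $O(1/y)$ and $O(1)$. Hence for $R\ge2$ and $0<\theta<\pi$,
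\begin{align}\label{eq-arc}
\log|\hat G(Re^{i\theta})|\le a^{-1}R\sin\theta\,\log R+O(R)+\log(1/\sin\theta).
\end{align}

Fix $y_0>0$ with $\hat G(iy_0)\ne0$. By reflection, the harmonic measure of $iy_0$ equals
\[
\frac{2y_0}{\pi R}\bigl(1+O(R^{-2})\bigr)\sin\theta\,d\theta
\]
on the semicircle. On the diameter it equals $(y_0/\pi)k_R(\omega)\,d\omega$, where
\[
k_R(\omega)=\frac1{\omega^2+y_0^2}-\frac{R^2}{R^4+y_0^2\omega^2}\in[0,y_0^{-2}].
\]
By~\eqref{eq-arc}, the semicircle contributes at most $(y_0/a)\log R+O(1)$ to~\eqref{eq-Jensen}. On the diameter, write $\log^-S=\max\{0,-\log S\}$. By~\eqref{eq-log},
\[
2\log|\hat G|\le-\log^-S+(1+|g|^2)S,
\]
and the last term is integrable over $\R$. Since $S$ is even, \eqref{eq-Jensen} yields
\[
\int_0^Rk_R(\omega)\log^-S(\omega)\,d\omega\le\frac\pi a\log R+O(1).
\]
Fix $A$ large. For $A\le\omega\le R/A$, we have $\omega^2k_R(\omega)\ge1-(1+y_0^2)/A^2$. Also, $\log^-S$ is integrable on $[1,A]$ by part~(a). Replacing $R$ by $AR$, we obtain
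\[
\Bigl(1-\frac{1+y_0^2}{A^2}\Bigr)\limsup_{R\to\infty}\frac1{\log R}\int_1^R\frac{\log^-S(\omega)}{\omega^2}\,d\omega\le\frac\pi a.
\]
Let $A\to\infty$.
\end{pfof}

\section{Proof of Theorem~\ref{thm-high}}
\label{sec-high}

Assume (A) throughout this section, with $f=f_1$ ergodic. Subsection~\ref{sec-charts} shows that on local unstable manifolds, the past of the signal is uniformly well approximated by polynomials. In Subsection~\ref{sec-SRB}, we build a function $w$ that nearly annihilates these polynomials at all scales simultaneously, and this proves part~(b). In Subsection~\ref{sec-entropy}, we count sign patterns of polynomials to prove part~(a).

\subsection{Analytic unstable manifolds}
\label{sec-charts}

Let $\chi\in(0,\lambda_1)$ be a number that is not a Lyapunov exponent, and let $m$ be the dimension of $E^\chi=\bigoplus_{\lambda_i>\chi}E_i$. For almost every $x$, the strong unstable manifold
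\[
W^\chi(x)=\Bigl\{y:\limsup_{n\to\infty}n^{-1}\log d(f^{-n}x,f^{-n}y)\le-\chi\Bigr\}
\]
is tangent to $E^\chi(x)$. It equals $W^u(x)$ if $\chi$ is smaller than every positive exponent. Set
\[
I=[-1,1]^m,\qquad B=\{z\in\C^m:|z|<2\sqrt m\},
\]
where $|z|$ is the Euclidean norm. Let $\Leb$ be normalised Lebesgue measure on $I$, and let $X_\C$ be a complexification of $X$. The next lemma is the holomorphic form of Pesin's unstable manifold theorem.

\begin{lemma}\label{lem-chart}
There are constants $C,\rho>0$ and measurable families of holomorphic maps $\Phi_x:B\to X_\C$ and $g_x:B\to B$, defined for almost every $x$ and sending real points to real points, with the following properties.
\begin{itemize}
\item[(a)] $\Phi_x(0)=x$, and $\Phi_x$ embeds $B\cap\R^m$ as a neighbourhood of $x$ in $W^\chi(x)$. If $y\in W^\chi(x)$, then $f^{-n}y\in\Phi_{f^{-n}x}(I)$ for all large $n$.
\item[(b)] $f^{-1}\circ\Phi_x=\Phi_{f^{-1}x}\circ g_x$. Also, $|g_x(z)|\le e^{-\chi}|z|$ and $|g_x(z)-g_x(z')|\ge C^{-1}|z-z'|$.
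\item[(c)] For each $t\le0$, the function $v\circ f_t\circ\Phi_x$ is holomorphic on $B$ and bounded by $C$. The same holds jointly in $(t,z)$ on $\{t\in\C:|t|<\rho\}\times B$.
\end{itemize}
\end{lemma}

\begin{proof}
We follow the usual construction~\cite{BP07,LY2} in complex coordinates. Choose $\eps\in(0,\chi/5)$ so that no exponent lies in $[\chi-5\eps,\chi+5\eps]$. Form Lyapunov charts $\Psi_x$ by composing the Lyapunov linear change of coordinates with a translate of a chart from a fixed finite analytic atlas. These charts are holomorphic and uniformly Lipschitz. The derivative at $0$ of $\tilde f_x=\Psi_{fx}^{-1}\circ f\circ\Psi_x$ is block diagonal, with an $m\times m$ block $A_x$ and a complementary block $A_x'$ satisfying
\[
\|A_x^{-1}\|\le e^{-\chi-3\eps},\qquad\|A_x\|\ll1,\qquad\|A'_x\|\le e^{\chi-3\eps}.
\]
There is a measurable radius $r(x)$, uniformly as small as we wish, such that $e^{-\eps}\le r(fx)/r(x)\le e^\eps$ and such that $D\tilde f_x-D\tilde f_x(0)$ is as small as we wish on the ball of radius $2r(x)$. The proof of this estimate uses only temperedness of the charts and a bound on the second derivatives of $f$. It is therefore valid on the complex ball.

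The Hadamard-Perron graph transform is a contraction on families of $1$-Lipschitz graphs through $0$ over the balls $\{u\in\C^m:|u|<r(x)\}$. It preserves the closed subset of families that are holomorphic and real on real points. Hence the invariant family of graphs $\varphi_x$ has both properties. In the coordinate $u$, the map $\tilde f_x$ expands distances on the graph by a factor that is at least $e^{\chi+2\eps}$ and is uniformly bounded. Put $\Phi_x(z)=\Psi_x(u,\varphi_x(u))$ with $u=r(x)z/(2\sqrt m)$. This gives~(b). The real points of the graph form the usual local strong unstable manifold, which contains every point whose backward orbit stays in the charts and converges at a rate faster than $\chi-2\eps$. Since $r(f^{-n}x)\ge e^{-\eps n}r(x)$, we obtain~(a).

By analytic dependence for differential equations, $(t,y)\mapsto v(f_ty)$ is holomorphic and bounded on a neighbourhood of $[-1,0]\times\operatorname{supp}\mu$ in $\C\times X_\C$. Taking $r$ small gives~(c) for $|t|<\rho$ and for $t\in[-1,0]$. The case $t<-1$ then follows from~(b).
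\end{proof}

Write $g_x^n=g_{f^{-(n-1)}x}\circ\cdots\circ g_x$, so that $f^{-n}\circ\Phi_x=\Phi_{f^{-n}x}\circ g^n_x$.

Let $\Pol_N$ denote the real polynomials in $m$ variables of degree at most $N$, where $N\ge1$, and let $|p|_I=\sup_I|p|$. We use four standard facts about them.

\begin{prop}\label{prop-poly}
\begin{itemize}
\item[(a)] If $\psi$ is holomorphic on $B$ and real on $I$, then there exists $p\in\Pol_N$ with $|\psi-p|_I\le2^{-N}\sup_B|\psi|$.
\item[(b)] If $p\in\Pol_N$ and $z\in\C^m$ with $|z|\le\theta\le\frac12$, then $|p(z)|\le e^{2m\theta N}|p|_I$.
\item[(c)] Let $L$ be a linear functional on $\Pol_N$ with $|Lp|\le\delta|p|_I$. The unique $q\in\Pol_N$ such that $Lp=\int pq\,d\Leb$ for all $p\in\Pol_N$ satisfies $|q|_I\le(N+1)^{2m}\delta$.
\item[(d)] If $p_1,\dots,p_k\in\Pol_N$, then the sets $\{p_i\le0\}$ generate a partition of $\R^m$ with at most $(CkN)^m$ elements, where $C$ depends only on $m$.
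\end{itemize}
\end{prop}

\begin{proof}
(a) Let $z\in I$. Cauchy's estimate for $s\mapsto\psi(sz)$ on $|s|<2$ bounds the homogeneous Taylor term of degree $k$ by $2^{-k}\sup_B|\psi|$. Sum over $k>N$.

(b) In one variable, Bernstein's inequality states that $|p(z)|\le e^{N|\Im\arccos z|}\sup_{[-1,1]}|p|$. For $|z|\le\frac12$, we have $|\Im\arccos z|\le|\arcsin z|\le2|z|$. Apply this to each variable in turn.

(c) Expanding in products of Legendre polynomials gives $|p|_I\le(N+1)^m|p|_{L^2(\Leb)}$ on $\Pol_N$. Hence $|q|_{L^2(\Leb)}\le(N+1)^m\delta$. Apply the same inequality to $q$.

(d) For strict sign patterns, this is Warren's theorem~\cite{Warren68}. To reduce to that case, choose one point in each element and replace $p_i$ by $p_i-\eps$ with $\eps>0$ small.
\end{proof}

\subsection{SRB measures}
\label{sec-SRB}

The SRB property is used only through the following crude estimate.

\begin{prop}\label{prop-dom}
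Suppose that $\mu$ is an SRB measure. There are sets $\Lambda$ of measure arbitrarily close to $1$, and constants $C=C(\Lambda)$, such that
\[
\int_\Lambda(f^n\circ\Phi_{f^{-n}x})_*\Leb\,d\mu(x)\le C^{n+1}\mu\quad\text{for all $n\ge0$.}
\]
\end{prop}

\begin{proof}
Let $\xi$ be the partition from Subsection~\ref{sec-smooth}. By~\cite[Corollary~6.1.4]{LY1}, its conditional measures have positive continuous densities. Inside an unstable manifold, the manifolds $W^\chi$ form a Lipschitz foliation (\cite[Section~8]{LY2}, \cite[Appendix]{BPS99}). Consider the measurable partition $\zeta(x)=\xi(x)\cap W^\chi(x)$. By Fubini's theorem, for almost every $x$ the measure $\mu^\zeta_x$ dominates a positive multiple of volume on a neighbourhood of $x$ in $W^\chi(x)$.

Let $\Leb_r$ be the restriction of $\Leb$ to $\{|z|\le r\}$. For some $r\in(0,1)$, the set $\Gamma=\{x:(\Phi_x)_*\Leb_r\le r^{-1}\mu_x^\zeta\}$ therefore has positive measure, and
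\begin{align}\label{eq-Gamma}
\int_\Gamma(\Phi_x)_*\Leb_r\,d\mu(x)\le r^{-1}\mu.
\end{align}
Choose $j_0$ with $\sqrt m\,e^{-\chi j_0}\le r$. Let $\Lambda$ be the set of $x$ such that for every $n\ge0$, there exists $j\in[n+j_0,2n+J]$ with $f^{-j}x\in\Gamma$. By the ergodic theorem, $\mu(\Lambda)\to1$ as $J\to\infty$.

Take such $x,n,j$. By Lemma~\ref{lem-chart}(b), the map $g^{j-n}_{f^{-n}x}$ sends $I$ into $\{|z|\le r\}$ and pushes $\Leb$ forward to at most $C^{m(j-n)}\Leb_r$. Hence
\[
(f^n\circ\Phi_{f^{-n}x})_*\Leb\le C^{m(n+J)}\sum_{j=0}^{2n+J}1_\Gamma(f^{-j}x)\,(f^j\circ\Phi_{f^{-j}x})_*\Leb_r.
\]
By~\eqref{eq-Gamma} and invariance of $\mu$, the integral of each summand is at most $r^{-1}\mu$.
\end{proof}

The key step is the construction of a function whose correlation with $v$ decays doubly exponentially.

\begin{lemma}\label{lem-w}
Suppose that $\mu$ is an SRB measure and that $0<a<\lambda(v)$. Then there exist $w\in L^\infty(X)$ and $c>0$ such that $G(t)=\int_Xv\circ f_{-t}\,w\,d\mu$ satisfies $G(0)>0$ and $G(t)=O(\exp(-ce^{at}))$ as $t\to+\infty$.
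\end{lemma}

\begin{proof}
Take $\chi\in(a,\lambda(v))$. After scaling $v$, we can suppose that $|v|\le1$ on $X$ and that the bound in Lemma~\ref{lem-chart}(c) is $1$. Define
\[
q_{0,x}=v\circ\Phi_x-\int v\circ\Phi_x\,d\Leb,\qquad\text{so that $|q_{0,x}|_I\le2$.}
\]
Since $\chi<\lambda(v)$, we have $dv|_{E^\chi(x)}\ne0$, and hence $q_{0,x}\not\equiv0$, on a set of positive measure. Choose $\Lambda$ in Proposition~\ref{prop-dom} so that
\[
\delta=\int_\Lambda\int q_{0,x}^2\,d\Leb\,d\mu(x)\in(0,1].
\]

\vspace{1ex}\noindent{\em Choice of scales.}
Since $a<\chi$, there is an integer $\tau\ge1$ such that
\[
\theta=2\sqrt m\,e^{-\chi\tau}\quad\text{and}\quad K=\lceil e^{a\tau}\rceil\quad\text{satisfy}\quad2m\theta K\le\tfrac1{10}.
\]
Set $N_k=K^kN_0$, where the integer $N_0$ is so large that
\begin{align}\label{eq-N}
\sum_{k\ge0}e^{-N_k/4}\le\frac\delta2,\qquad3(N_{k+1}+1)^{2m}e^{-N_k/2}\le e^{-N_k/4}\quad\text{for all $k\ge0$.}
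\end{align}
Let $t_0=0$ and $t_k=T+(k-1)\tau$ for $k\ge1$, where the integer $T\ge\tau$ is chosen below. For $x\in\Lambda$, write
\[
x_k=f^{-t_k}x,\qquad\gamma_k=g_{x_k}^{t_{k+1}-t_k},\qquad\Theta_k=f^{t_k}\circ\Phi_{x_k}|_I.
\]
Then $\Theta_{k+1}\circ\gamma_k=\Theta_k$ and $|\gamma_k|\le\theta$ on $B$. In particular $\gamma_k(I)\subset I$.

\vspace{1ex}\noindent{\em Successive corrections.}
We suppress the dependence on $x$, and define signed measures on $I$ by
\[
W_0=q_0\Leb,\qquad W_{k+1}=(\gamma_k)_*W_k+q_{k+1}\Leb,
\]
where $q_{k+1}$ is the unique element of $\Pol_{N_{k+1}}$ for which $W_{k+1}$ annihilates $\Pol_{N_{k+1}}$. Each $q_k$ depends measurably on $x$. We claim that for $T$ large,
\begin{align}\label{eq-q}
|q_{k+1}|_I\le e^{-N_k/4}\quad\text{for all $k\ge0$ and $x\in\Lambda$.}
\end{align}
By Proposition~\ref{prop-poly}(c), it is enough to estimate $\int p\circ\gamma_k\,dW_k$ for $p\in\Pol_{N_{k+1}}$ with $|p|_I\le1$.

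For $k=0$, the measure $W_0$ annihilates constants, so
\[
\Bigl|\int p\circ\gamma_0\,dW_0\Bigr|\le2\sup\{|p(z)-p(0)|:|z|\le\sqrt m\,e^{-\chi T}\}.
\]
As $N_1$ is fixed, this tends to zero as $T\to\infty$, uniformly in $p$ and $x$. Fix $T$ so that~\eqref{eq-q} holds for $k=0$.

Now let $k\ge1$ and suppose that the bounds for $q_1,\dots,q_k$ are known. Then the total variation of $W_k$ is at most $2+\delta/2\le3$. By Proposition~\ref{prop-poly}(b),
\[
\sup_B|p\circ\gamma_k|\le e^{2m\theta KN_k}\le e^{N_k/10}.
\]
Since $W_k$ annihilates $\Pol_{N_k}$, Proposition~\ref{prop-poly}(a) gives
\[
\Bigl|\int p\circ\gamma_k\,dW_k\Bigr|\le3\cdot2^{-N_k}e^{N_k/10}\le3e^{-N_k/2}.
\]
Together with Proposition~\ref{prop-poly}(c) and~\eqref{eq-N}, this proves the claim.

\vspace{1ex}\noindent{\em The function $w$.}
By Proposition~\ref{prop-dom}, we can write $\int_\Lambda(\Theta_k)_*(q_k\Leb)\,d\mu(x)=w_k\,\mu$, where $|w_0|_\infty\le2C$ and $|w_k|_\infty\le C^{t_k+1}e^{-N_{k-1}/4}$ for $k\ge1$. Since $t_k$ grows linearly and $N_k$ grows exponentially, $w=\sum_{k\ge0}w_k$ converges in $L^\infty(X)$. Moreover,
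\begin{align}\label{eq-G}
G(t)=\int_\Lambda\sum_{j\ge0}\int(v\circ f_{-t}\circ\Theta_j)\,q_j\,d\Leb\,d\mu(x).
\end{align}
When $t=0$, the term $j=0$ contributes $\delta$ and the remaining terms contribute at most $\delta/2$ in absolute value. So $G(0)>0$.

Suppose that $t\in[t_k,t_{k+1}]$ with $k\ge1$. By construction, $\sum_{j\le k}(\Theta_j)_*(q_j\Leb)=(\Theta_k)_*W_k$. Hence the terms with $j\le k$ in~\eqref{eq-G} add up to $\int v\circ f_{t_k-t}\circ\Phi_{x_k}\,dW_k$. By Lemma~\ref{lem-chart}(c) and Proposition~\ref{prop-poly}(a), this has modulus at most $3\cdot2^{-N_k}$. Using~\eqref{eq-q} for the other terms,
\[
|G(t)|\le3\cdot2^{-N_k}+\sum_{j\ge k}e^{-N_j/4}\ll e^{-N_k/4}.
\]
Finally, $N_k\ge e^{a\tau k}\ge e^{-aT}e^{at}$.
\end{proof}

\begin{pfof}{Theorem~\ref{thm-high}(b)}
Apply Theorem~\ref{thm-main} to the function $w$ in Lemma~\ref{lem-w}, and let $a$ increase to $\lambda(v)$.
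\end{pfof}

\subsection{General ergodic measures}
\label{sec-entropy}

In the next two propositions, suppose that $h(v)>0$. Take $\chi$ smaller than every positive exponent, so that $m=d_u$ and $W^\chi=W^u$.

\begin{prop}\label{prop-approx}
Suppose that $\int e^{\kappa|\omega|}S\,d\omega<\infty$ for some $\kappa>0$, and let $b>\pi/\kappa$. For $n\ge1$ and $t\in[0,n]$, there is a decomposition $v\circ f_t=A_{t,n}+D_{t,n}+E_{t,n}$, valid almost everywhere, such that:
\begin{itemize}
\item[(a)] $D_{t,n}$ is $\Pi$-measurable, and $\sup_{t\in[0,n]}|E_{t,n}|_2\to0$ as $n\to\infty$.
\item[(b)] $A_{t,n}$ is a smooth function. For almost every $x$, there exists $p\in\Pol_N$ with $|A_{t,n}\circ\Phi_x-p|_I\le2^{-n}$, where $N\ll e^{bn}$ depends only on $n$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Qu=u-\E(u|\Pi)$. This is an orthogonal projection commuting with the flow, so the spectral measure of $Qv$ is dominated by $\sigma$. It is also absolutely continuous, since its image in $\R/2\pi\Z$ is absolutely continuous by~\cite{RS61}. Hence it is dominated by $S\,d\omega/2\pi$. By the spectral theorem, $V(t)=Q(v\circ f_t)$ extends to a bounded holomorphic $L^2$-valued function on the strip $|\Im t|<\kappa/2$.

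The function $\psi(s)=\frac\kappa\pi\log\frac{1+s}{1-s}$ maps the unit disc onto this strip. Let $c_k(y)$ be the $k$th Taylor coefficient at $0$ of $s\mapsto v(f_{\psi(s)}y)$. By Lemma~\ref{lem-chart}(c) and Cauchy's estimates, $c_k\circ\Phi_x$ is holomorphic on $B$ and bounded by $C^{k+1}$, with $C$ independent of $x$ and~$k$. The Taylor coefficients of $V\circ\psi$ are $Qc_k$. Since $V\circ\psi$ is bounded on the whole disc, $|Qc_k|_2\ll1$.

For $t\in[0,n]$, we have $t=\psi(s)$ with $s=\tanh(\pi t/2\kappa)\in[0,1-e^{-\pi n/\kappa}]$. Define
\[
A_{t,n}=\sum_{k\le e^{bn}}c_ks^k,\qquad D_{t,n}=\E(v\circ f_t-A_{t,n}|\Pi),\qquad E_{t,n}=Q(v\circ f_t-A_{t,n}).
\]
Then
\[
|E_{t,n}|_2\ll\sum_{k>e^{bn}}s^k\le e^{\pi n/\kappa}\exp(-e^{(b-\pi/\kappa)n})\to0.
\]
Also, $|A_{t,n}\circ\Phi_x|\le\exp(C'e^{bn})$ on $B$ for some constant $C'$, so part~(b) follows from Proposition~\ref{prop-poly}(a).
\end{proof}

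For a partition $\cP$, write $\cP^n=\bigvee_{j=0}^{n-1}f^{-j}\cP$.

\begin{prop}\label{prop-cond}
If $\xi$ satisfies {\rm (U1)} and {\rm (U2)}, and $\cP$ is a finite partition, then $H(\cP^n|\xi)\ge nh_\mu(f,\cP)-o(n)$.
\end{prop}

\begin{proof}
By (U2), almost every atom of $\xi$ is, modulo a null set, a countable union of atoms of $f^{-1}\xi$. Number these measurably in order of decreasing conditional measure, and let $\iota(x)$ be the number of the one containing $x$. Then $\iota(x)\le1/\mu^\xi_x((f^{-1}\xi)(x))$, so $\log\iota$ is integrable. Hence the partition $\beta$ into level sets of $\iota$ has finite entropy. Moreover $f^{-1}\xi=\xi\vee\beta$, and so $f^{-n}\xi=\xi\vee\beta^n$.

Let $\cR=\cP\vee\beta$. Then $H(\cR^n|\xi)\ge H(f^{-n}\xi|\xi)=nh_\mu(f)$, while $H(\cR^n)\le nh_\mu(f)+o(n)$. By monotonicity of mutual information,
\[
H(\cP^n)-H(\cP^n|\xi)\le H(\cR^n)-H(\cR^n|\xi)=o(n).
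\]
Since $H(\cP^n)\ge nh_\mu(f,\cP)$, the result follows.
\end{proof}

\begin{pfof}{Theorem~\ref{thm-high}(a)}
By (A), the function $\int v\circ f_t\,v\,d\mu=\int e^{it\omega}\,d\sigma$ is analytic at $t=0$. If the Fourier transform of a finite positive measure is holomorphic on the disc $|t|<\rho$, then the measure integrates $e^{\kappa|\omega|}$ for all $\kappa<\rho$; see~\cite[Chapter~7]{Lukacs}. Hence $\kappa(v)>0$.

Now suppose that $h(v)>0$, and let $0<\kappa<\kappa(v)$ and $b>\pi/\kappa$. Let $\cP$ be the partition generated by finitely many sets
\[
\{v\circ f_{s_i}\le a_i\},\quad i=1,\dots,\ell,\qquad\text{where $s_i\in[0,1]$ and $\mu(v=a_i)=0$.}
\]
The supremum of $h_\mu(f,\cP)$ over such partitions is $h(v)$. We show that $h_\mu(f,\cP)\le mb$.

Given $\eps>0$, choose $\delta>0$ so that $\mu(|v-a_i|\le2\delta)<\eps$ for all $i$. By (U1) and Lemma~\ref{lem-chart}(a), $\mu^\xi_x(f^k\Phi_{f^{-k}x}(I))\to1$ almost everywhere as $k\to\infty$. So after replacing $\xi$ by $f^{-k}\xi$ with $k$ large, we can suppose that
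\[
\int_X\mu_x^\xi(\Phi_x(I))\,d\mu(x)>1-\eps.
\]
For $1\le i\le\ell$ and $0\le j<n$, write $t=s_i+j$ and define
\[
Z_{ij}=\{|v\circ f_t-a_i|\le2\delta\}\cup\{|E_{t,n}|>\delta\}.
\]
For $n$ large, $2^{-n}\le\delta$ and $\mu(Z_{ij})<2\eps$ for all $i,j$.

Fix $x$ in a set of full measure. By (U3), each $D_{t,n}$ is constant $\mu^\xi_x$-almost everywhere. By Proposition~\ref{prop-approx}, there are polynomials $p_{ij}\in\Pol_N$ such that $v(f_ty)-a_i$ and $p_{ij}(z)$ have the same sign for $\mu_x^\xi$-almost every $y=\Phi_x(z)$ in $\Phi_x(I)\setminus Z_{ij}$. Let $\cQ_x$ be the partition of $X$ generated by $\Phi_x(I)$ and the sets $\Phi_x(I\cap\{p_{ij}\le0\})$. By Proposition~\ref{prop-poly}(d),
\[
\log\#\cQ_x\le\log(1+(C\ell nN)^m)\le mbn+O(\log n).
\]
Given $\cQ_x$, the event $\{v\circ f_t\le a_i\}$ can be guessed with error probability at most $e_{ij}(x)=\mu_x^\xi(Z_{ij})+1-\mu_x^\xi(\Phi_x(I))$. The entropy of an event of probability $q$ is at most $2\sqrt q$. Since these $\ell n$ events generate $\cP^n$, we obtain
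\[
H_{\mu_x^\xi}(\cP^n)\le mbn+O(\log n)+2\sum_{i,j}e_{ij}(x)^{1/2}.
\]
Integrating over $x$ and using Jensen's inequality,
\[
H(\cP^n|\xi)\le mbn+O(\log n)+2\ell n\sqrt{3\eps}.
\]
By Proposition~\ref{prop-cond}, $h_\mu(f,\cP)\le mb+2\ell\sqrt{3\eps}$, and $\eps$ is arbitrary.

It follows that $h(v)\le d_ub$ for every $b>\pi/\kappa$, and hence that $\kappa(v)\le\pi d_u/h(v)$. Reversing time preserves $S$ and $h(v)$ and exchanges $d_u$ with $d_s$.
\end{pfof}

\section{Examples}
\label{sec-ex}

\subsection{Geodesic flows and the Lorenz attractor}

\begin{prop}\label{prop-geo}
Let $f_t$ be the geodesic flow of a closed connected surface of curvature $-1$, with Liouville measure. Let $v$ be the lift to the unit tangent bundle of a nonconstant real eigenfunction of the Laplacian. Then $h(v)=\lambda(v)=d_u=d_s=1$ and $\kappa(v)=\pi$, and equality holds in~\eqref{eq-high}.
\end{prop}

\begin{proof}
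The exponents are $1,0,-1$ and the entropy is $1$. Each Oseledets line projects to a line on the surface that is parallel or perpendicular to the geodesic. So $dv$ is nonzero on each of them on a set of positive measure, and $\lambda(v)=1$. The invariant subbundle $\bigcap_t\ker d(v\circ f_t)$ is a sum of Oseledets lines, and hence it is zero. The map $x\mapsto(v(f_tx))_{t\in\R}$ is therefore injective near almost every point. Thus it is countable-to-one on a set of full measure, so it preserves entropy and $h(v)=1$.

Write the eigenvalue as $s(1-s)$. By the mean value property of eigenfunctions,
\[
\int_Xv\circ f_t\,v\,d\mu=|v|_2^2\,P_{-s}(\cosh t).
\]
The Legendre function $P_{-s}$ is holomorphic on $\C\setminus(-\infty,-1]$, so the right-hand side is holomorphic for $|\Im t|<\pi$. By~\cite[Chapter~7]{Lukacs} again, $\kappa(v)\ge\pi$. Now combine Theorem~\ref{thm-high} with~\eqref{eq-upper}.
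\end{proof}

The classical Lorenz equations
\[
\dot x_1=10(x_2-x_1),\qquad\dot x_2=28x_1-x_2-x_1x_3,\qquad\dot x_3=x_1x_2-\tfrac83x_3,
\]
have an attractor supporting an ergodic SRB measure $\mu$; see~\cite{Tucker02,APPV09}.

\begin{cor}\label{cor-Lorenz}
For the observable $v=x_1$, the function $\log S$ is locally integrable, \eqref{eq-high} holds with $\lambda(v)=\lambda_1$, and $0<\kappa(v)\le\pi/\lambda_1$.
\end{cor}

\begin{proof}
Suppose that $dx_1$ annihilates $E_1$ almost everywhere. By invariance, so do $d\dot x_1$ and $d\ddot x_1$. These three differentials are independent wherever $x_1\ne0$, so $\mu$ is carried by the plane $x_1=0$. But the only invariant probability measure on that plane is the point mass at the origin. Hence $\lambda(v)=\lambda_1$, and Theorem~\ref{thm-high} applies.
\end{proof}

\subsection{Limits to improving Theorem~\ref{thm-broad}}

The full shift on any finite alphabet is conjugate, by a H\"older map, to a horseshoe of a $C^\infty$ surface diffeomorphism. Functions of the zeroth symbol extend to $C^\infty$ observables. So it is enough to construct the following examples on a full shift.

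The first one adapts the technique of dithered noise shaping from signal processing.

\begin{prop}\label{prop-shape}
For every nonzero real sequence $(a_k)_{k\ge0}\in\ell^1$, there is a $C^\infty$ diffeomorphism with an ergodic measure and a $C^\infty$ observable such that $h(v)>0$ and $S(\omega)=|\sum_{k\ge0}a_ke^{ik\omega}|^2$.
\end{prop}

\begin{proof}
We may shift the sequence and rescale $v$, so suppose that $a_0=1$ and work up to a constant factor. Take independent variables $U_n$, uniform on $[0,1]$, and independent fair signs $\eps_n=\pm1$. Set
\[
s_n=\sum_{k\ge1}a_ke_{n-k},\qquad v_n=\lfloor s_n+U_n\rfloor+\eps_n,\qquad e_n=v_n-s_n\in[-2,2].
\]
The law of $\lfloor s+U_n\rfloor$ has mean $s$ and depends continuously on $s$. So these equations define a Feller chain on the compact space $[-2,2]^\N$ of pasts of $(e_n)$, and it has an ergodic stationary version. The $e_n$ are martingale differences with variance at least $1$. Hence $v_n=\sum_{k\ge0}a_ke_{n-k}$ has the required spectrum up to a positive factor. The process $v_n$ takes finitely many integer values, and the signs $\eps_n$ give it entropy at least $\log2$.
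\end{proof}

The second example uses a construction of Grillenberger~\cite{Grill73}.

\begin{prop}\label{prop-Grill}
There is a $C^\infty$ diffeomorphism with an ergodic measure of positive entropy such that $\essinf S=0$ for every H\"older observable.
\end{prop}

\begin{proof}
Let $\cA_0$ be an alphabet with five symbols. Let $\cA_{n+1}$ consist of all concatenations that use each word of $\cA_n$ exactly once. The number $R_n$ and length $L_n$ of the words in $\cA_n$ satisfy $R_{n+1}=R_n!$ and $L_{n+1}=R_nL_n$. Since $\log R!\ge R(\log R-1)$,
\[
L_n^{-1}\log R_n\ge\log5-\sum_{k\ge0}L_k^{-1}>\tfrac13.
\]
Let $\mu_n$ be the shift-invariant measure obtained by concatenating independent uniformly chosen words of $\cA_n$ and placing the origin uniformly within one of them. Its entropy is $L_n^{-1}\log R_n$. Let $\mu$ be a limit point of the $\mu_n$. By upper semicontinuity, its entropy is at least $\frac13$.

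Let $v$ be H\"older; implied constants may depend on $v$. We use repeatedly that the sum of $v\circ f^j$ over the positions occupied by a word is determined by that word up to $O(1)$. In particular, the average of $v$ over any word in $\cA_{n+1}$ is within $O(1/L_n)$ of a constant depending only on $n$. For every $n$, almost every sequence is a concatenation of such words. So Birkhoff limits are constant almost everywhere, and $\mu$ is ergodic.

Fix $n$, and write $L=L_{n+1}$, $R=R_{n+1}$, $M=L^3$ and $v_M=\sum_{j<M}v\circ f^j$. Under $\mu_{n+1}$, we have $v_M=\Psi+O(L)$, where $\Psi$ is a function of $L^2$ consecutive words, that is, of $L^2$ independent uniform permutations of $\cA_n$. A transposition in one permutation rearranges at most five subwords, so it changes $\Psi$ by $O(1)$. Revealing the entries of the permutations one at a time therefore gives a martingale with $L^2R_n=M/L_n$ bounded increments. With $c=\E\Psi=O(M)$, we obtain
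\[
\int(v_M-c)^2\,d\mu_{n+1}\ll M/L_n+L^2.
\]

For $k>n+1$, consider under $\mu_k$ the $L^2+1$ consecutive words of $\cA_{n+1}$ starting with the one that contains the origin. Condition on the position of the origin in that word. The law of these words is invariant under relabelling $\cA_{n+1}$. With probability at least $1-L^2/R$, they lie in a single word of $\cA_{n+2}$ and so are distinct. Hence the laws of the symbols in positions $0,\dots,M-1$ under $\mu_k$ and $\mu_{n+1}$ differ by $O(L^4/R)$ in total variation. The same then holds for $\mu$. Since $R\ge e^{L/3}$,
\[
\frac1M\int(v_M-c)^2\,d\mu\ll\frac1{L_n}+\frac1L+\frac{L^7}{R}\to0\quad\text{as $n\to\infty$.}
\]
The left-hand side is a Fej\'er mean of the spectral measure of $v-c/M$, which has the same absolutely continuous part as $\sigma$. It is therefore at least $\essinf S$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APPV09}
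V.~Ara\'ujo, M.~J. Pacifico, E.~R. Pujals and M.~Viana. Singular-hyperbolic attractors are chaotic. {\em Trans. Amer. Math. Soc.} {\bf 361} (2009) 2431--2485.

\bibitem{BP07}
L.~Barreira and Ya.~Pesin. {\em Nonuniform Hyperbolicity.} Cambridge University Press, 2007.

\bibitem{BPS99}
L.~Barreira, Ya.~Pesin and J.~Schmeling. Dimension and product structure of hyperbolic measures. {\em Ann. of Math.} {\bf 149} (1999) 755--783.

\bibitem{BSW18}
A.~Borichev, M.~Sodin and B.~Weiss. Spectra of stationary processes on $\Z$. In {\em 50 Years with Hardy Spaces}, Birkh\"auser, 2018. arXiv:1701.03407.

\bibitem{CJV08}
A.~Cheskidov, M.~S. Jolly and E.~S. Van Vleck. On a relation between Lyapunov exponents and the radius of analyticity. {\em Indiana Univ. Math. J.} {\bf 57} (2008).

\bibitem{Duren}
P.~L. Duren. {\em Theory of $H^p$ Spaces.} Academic Press, 1970.

\bibitem{Fraczek97}
K.~Fr\k{a}czek. On a function that realizes the maximal spectral type. {\em Studia Math.} {\bf 124} (1997) 1--7.

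\bibitem{FM81}
U.~Frisch and R.~Morf. Intermittency in nonlinear dynamics and singularities at complex times. {\em Phys. Rev. A} {\bf 23} (1981) 2673--2705.

\bibitem{GS75}
J.~P. Gollub and H.~L. Swinney. Onset of turbulence in a rotating fluid. {\em Phys. Rev. Lett.} {\bf 35} (1975) 927--930.

\bibitem{GM09}
G.~A. Gottwald and I.~Melbourne. On the validity of the 0--1 test for chaos. {\em Nonlinearity} {\bf 22} (2009) 1367--1382.

\bibitem{GM16}
G.~A. Gottwald and I.~Melbourne. Broadband nature of power spectra for intermittent maps with summable and nonsummable decay of correlations. {\em J. Phys. A} {\bf 49} (2016) 174003. arXiv:1511.00172.

\bibitem{Grill73}
C.~Grillenberger. Constructions of strictly ergodic systems I. Given entropy. {\em Z. Wahrscheinlichkeitstheorie verw. Gebiete} {\bf 25} (1973) 323--334.

\bibitem{KK24}
P.~Koltai and P.~Kunde. A Koopman--Takens theorem: linear least squares prediction of nonlinear time series. {\em Comm. Math. Phys.} {\bf 405} (2024). arXiv:2308.02175.

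\bibitem{Koosis}
P.~Koosis. {\em The Logarithmic Integral I.} Cambridge University Press, 1988.

\bibitem{LY1}
F.~Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms. Part I: Characterization of measures satisfying Pesin's entropy formula. {\em Ann. of Math.} {\bf 122} (1985) 509--539.

\bibitem{LY2}
F.~Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms. Part II: Relations between entropy, exponents and dimension. {\em Ann. of Math.} {\bf 122} (1985) 540--574.

\bibitem{Lukacs}
E.~Lukacs. {\em Characteristic Functions.} Second edition, Griffin, 1970.

\bibitem{MSS16}
J.~Maldacena, S.~H. Shenker and D.~Stanford. A bound on chaos. {\em J. High Energy Phys.} (2016), no.~8, 106.

\bibitem{MG08}
I.~Melbourne and G.~A. Gottwald. Power spectra for deterministic chaotic dynamical systems. {\em Nonlinearity} {\bf 21} (2008) 179--189.

\bibitem{PCASA19}
D.~E. Parker, X.~Cao, A.~Avdoshkin, T.~Scaffidi and E.~Altman. A universal operator growth hypothesis. {\em Phys. Rev. X} {\bf 9} (2019) 041017.

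\bibitem{RS61}
V.~A. Rokhlin and Ya.~G. Sinai. Construction and properties of invariant measurable partitions. {\em Dokl. Akad. Nauk SSSR} {\bf 141} (1961) 1038--1041.

\bibitem{Ruelle86}
D.~Ruelle. Resonances of chaotic dynamical systems. {\em Phys. Rev. Lett.} {\bf 56} (1986) 405--407.

\bibitem{Sigeti95}
D.~E. Sigeti. Exponential decay of power spectra at high frequency and positive Lyapunov exponents. {\em Physica D} {\bf 82} (1995) 136--153.

\bibitem{Tucker02}
W.~Tucker. A rigorous ODE solver and Smale's 14th problem. {\em Found. Comput. Math.} {\bf 2} (2002) 53--117.

\bibitem{Warren68}
H.~E. Warren. Lower bounds for approximation by nonlinear manifolds. {\em Trans. Amer. Math. Soc.} {\bf 133} (1968) 167--178.

\end{thebibliography}

\end{document}
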